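\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage[margin=2.1cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator\dvg{div}
\DeclareMathOperator\cof{cof}
\DeclareMathOperator\dist{dist}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\SSS{\mathbb{S}}
\newcommand\cC{\mathscr{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cN{\mathcal{N}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\dpt{\partial_t}
\newcommand\wt{\widetilde}
\newcommand\loc{\mathrm{loc}}
\newcommand\norm[1]{\lVert #1\rVert}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
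\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Weak--strong uniqueness for the two-fluid model]{Weak--strong uniqueness for the two-fluid model with discontinuous viscosity and no surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two compressible fluids in $\R^d$, $d\in\{2,3\}$, with different pressure laws and different, density-dependent viscosities. They may be separated by a sharp interface, and there is no surface tension. We prove that a solution with Lipschitz velocity and sufficiently integrable acceleration is unique among all finite-energy weak solutions. The viscosity jump is arbitrary, no regularity is required of the interface or of the density, and the weak solution may a priori contain vacuum and unbounded densities. We prove the same result for incompressible fluids, where the weak solutions are those of P.-L.~Lions. It follows that weak solutions preserve a $\cC^{1+\alpha}$ interface in the regimes, local or global in time, where Zodji and Gancedo--Garc\'ia-Ju\'arez have constructed regular solutions. The proof compares the two solutions particle by particle. It uses a bi-Lipschitz map that equals the flow of the weak solution outside a set whose measure is controlled by the relative dissipation.
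\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Presentation of the model}
This paper is about uniqueness for the following model of two compressible viscous fluids in $\R^d$, $d\in\{2,3\}$:
\begin{equation}\label{C}
\begin{cases}
\dpt\rho+\dvg(\rho u)=0,\qquad \dpt(\rho c)+\dvg(\rho c\,u)=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla P(\rho,c)=\dvg \SSS(\rho,c,\nabla u).
\end{cases}
\end{equation}
The unknowns are the total density $\rho\geqslant0$, the mass fraction $c\in[0,1]$ of one of the fluids, and the common velocity $u$. The viscous stress is
\[
\SSS(\rho,c,\nabla u)=2\mu(\rho,c)\D u+\lambda(\rho,c)\dvg u\,I,\qquad \D u=\tfrac12(\nabla u+\nabla u^T).
\]
When $c$ is an indicator function, the fluids are immiscible, and the viscosity and the pressure law jump across the interface. The last equation then includes the continuity of the normal stress, without surface tension. We also treat the incompressible counterpart
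\begin{equation}\label{I}
\begin{cases}
\dpt\rho+\dvg(\rho u)=0,\qquad \dpt(\rho c)+\dvg(\rho c\,u)=0,\qquad \dvg u=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla \pi=\dvg\big(2\mu(\rho,c)\D u\big).
\end{cases}
\end{equation}

Two notions of solution are in use for these systems. Solutions with Lipschitz velocity carry the interface along their flow, but they are known to exist only for short times or under smallness conditions. Finite-energy weak solutions make sense for all times, but their definition says almost nothing about the interface. For instance, it does not rule out that the two fluids start to mix at once. The purpose of this paper is to show that the two notions agree as long as the first kind of solution exists.

\subsubsection{Constitutive laws and initial data}
The laws $P,\mu,\lambda$ are Borel functions on $[0,\infty)\times[0,1]$. For $\rho$ in a compact subset of $(0,\infty)$, they are bounded and Lipschitz in $\rho$, uniformly in $c$. We fix a reference density $\bar\rho>0$ and a far-field pressure $\bar P$, and we set
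\[
p=P-\bar P,\qquad H(\rho,c)=\rho\int_{\bar\rho}^{\rho}\frac{p(s,c)}{s^2}\,ds,\qquad H(0,c)=-p(0,c).
\]
We assume that, for some $\gamma>d/2$ and some positive constants $\mu_*,\mu^*,C_0$,
\begin{equation}\label{laws}
\mu_*\leqslant\mu\leqslant\mu^*,\qquad 0\leqslant\lambda\leqslant\mu^*,\qquad \rho^\gamma+|P(\rho,c)|\leqslant C_0\big(C_0+H(\rho,c)\big).
\end{equation}
The usual example is $P=A_+(c\rho)^{\gamma_+}+A_-((1-c)\rho)^{\gamma_-}$, with $\gamma=\min\gamma_\pm$. The initial data satisfy
\begin{equation}\label{data}
0\leqslant c_0\leqslant1,\quad 0<\rho_*\leqslant\rho_0\leqslant\rho^*,\quad u_0\in L^2(\R^d),\quad p(\rho_0,c_0)\in L^2(\R^d),\quad H(\rho_0,c_0)\in L^1(\R^d).
\end{equation}
For \eqref{I}, all conditions on $P$, $\lambda$ and $H$ are dropped, and $\dvg u_0=0$.

\subsubsection{Two classes of solutions}
We fix $0<T_*<\infty$. We write $L^r_T\mathcal X$ for $L^r((0,T),\mathcal X(\R^d))$, $\norm{\cdot}_s$ for the norm of $L^s(\R^d)$, and $\dot u=\dpt u+(u\cdot\nabla)u$.

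\begin{defi}\label{weak}
A \emph{finite-energy weak solution} of \eqref{C} is a triple $(c,\rho,u)$ with $0\leqslant c\leqslant1$, $\rho\geqslant0$,
\[
\rho\in L^2_\loc([0,T_*]\times\R^d),\qquad u\in L^2_{T_*}H^1,\qquad \rho|u|^2,\;H(\rho,c)\in L^\infty_{T_*}L^1,
\]
which satisfies \eqref{C} and the initial conditions in the sense of distributions, and such that for a.e.\ $t$
\begin{equation}\label{energy}
\int\Big(\frac12\rho|u|^2+H(\rho,c)\Big)(t)+\int_0^t\!\!\int\SSS(\rho,c,\nabla u):\nabla u\leqslant\int\Big(\frac12\rho_0|u_0|^2+H(\rho_0,c_0)\Big).
\end{equation}
For \eqref{I}, the density is bounded, the test functions in the momentum equation are divergence-free, and $H$ is omitted.
\end{defi}

The condition $\rho\in L^2_\loc$ is the usual one in the DiPerna--Lions theory. It is automatic when $\gamma\geqslant2$, and it holds for the solutions of \cite{VWY,NP,Wen}.

\begin{defi}\label{strong}
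A \emph{Lipschitz solution} of \eqref{C} is a distributional solution $(\wt c,\wt\rho,\wt u)$ with $0\leqslant \wt c\leqslant1$, $\wt\rho>0$, $\wt\rho^{\,\pm1}\in L^\infty$ and $\wt u\in L^\infty_{T_*}L^2\cap L^2_{T_*}H^1$, such that
\begin{equation}\label{hyp}
t^{\theta(1-\frac d{2\gamma})}\,\nabla\wt u\in L^2_{T_*}L^\infty,\qquad t^{\theta}\,\dot{\wt u}\in L^2_{T_*}(L^2\cap L^q)
\end{equation}
for some $\theta\in(0,\frac12)$ and some $q\in(d,\infty]$ with $\frac1q+\frac1{2\gamma}<\frac1d$. For \eqref{I}, we take $\gamma=\infty$ and $d<q<\infty$ in \eqref{hyp}, and we also require
\begin{equation}\label{hyppi}
\wt\pi=\pi_1+\pi_2,\qquad t^\theta\pi_1\in L^2_{T_*}L^\infty,\qquad t^\theta\nabla\pi_2\in L^2_{T_*}L^q.
\end{equation}
\end{defi}

No derivative of $\wt\rho$ or $\wt c$ appears in this definition, and no second derivative of $\wt u$.

\subsection{Review of known results}
Local solutions for two compressible fluids with a smooth sharp interface were constructed by Tani \cite{Tani}, Denisova \cite{Den}, and Kubo, Shibata and Soga \cite{KSS}. Hoff \cite{Hoff02} propagated $\cC^{1+\alpha}$ discontinuity curves for one fluid with constant viscosity. Our starting point is the work of Zodji \cite{Z1}, who solved \eqref{C} locally in time for piecewise H\"older densities and $\cC^{1+\alpha}$ interfaces, when the shear viscosity is close to a constant. Global results for small data followed in \cite{Z2,Z3}. For \eqref{I} in the plane, Gancedo and Garc\'ia-Ju\'arez \cite{GG} obtained global solutions with large velocities and a small viscosity contrast. Uniqueness for such solutions is proved in Lagrangian coordinates, as in \cite{DM,DFP}. This requires \emph{both} competing velocities to be Lipschitz.

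Global weak solutions of \eqref{I} with variable viscosity exist for all data, by the theory of P.-L.~Lions \cite{Lions}. Their uniqueness is a well-known open problem, even for $d=2$. For \eqref{C} with constant viscosities, weak solutions were constructed by Vasseur, Wen and Yu \cite{VWY}, Novotn\'y and Pokorn\'y \cite{NP}, and Wen \cite{Wen}.

Weak--strong uniqueness is usually proved with a relative energy; see Germain \cite{Ger}, Feireisl, Jin and Novotn\'y \cite{FJN}, and, for two fluids, Jin and Novotn\'y \cite{JN}. These arguments differentiate the density of the strong solution, so they exclude interfaces. For constant viscosity, rough densities can be compared in negative norms; see Hoff \cite{Hoff06} and Crin-Barat, De Nitti, \v Skondri\'c and Violini \cite{CDSV}. Recently, Vasseur and Zatorska \cite{VZ} proved the stability of measurable equilibria of \eqref{C}, again for constant viscosities, by transporting the reference state with the weak velocity.

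A jump of the viscosity creates a difficulty of a different kind. The relative energy inequality contains the term
\[
\int 2\big(\mu(\rho,c)-\mu(\wt\rho,\wt c)\big)\D\wt u:\D(u-\wt u).
\]
It is of size $\mathcal V^{1/2}\norm{\nabla(u-\wt u)}_2$, where $\mathcal V$ is the volume of the set $\{c\neq\wt c\}$. Even for a smooth interface, the transport equation only gives $\mathcal V'\lesssim\norm{u-\wt u}_{H^1}$. Formally, this leads to $\mathcal V'\lesssim\mathcal V^{1/2}$, which does not force $\mathcal V=0$. Fischer and Hensel \cite{FH} overcame this obstacle for incompressible fluids \emph{with surface tension}, by using the surface energy to control the interface error. That control is absent from \eqref{C} and \eqref{I}. To our knowledge, weak--strong uniqueness for a sharp interface with different viscosities and no surface tension was not known for either system, even for smooth interfaces and small jumps.

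\subsection{Main results}

\begin{theo}\label{thC}
Assume \eqref{laws} and \eqref{data}. If \eqref{C} has a Lipschitz solution on $[0,T_*]$, then every finite-energy weak solution with the same initial data coincides with it almost everywhere on $(0,T_*)\times\R^d$.

The same holds in a bounded Lipschitz domain with the no-slip condition. In that case $u,\wt u\in L^2_{T_*}H^1_0$, and the two continuity equations hold in $\R^d$ after extension by zero.
\end{theo}

\begin{theo}\label{thI}
Assume $\mu_*\leqslant\mu\leqslant\mu^*$ and \eqref{data}. If \eqref{I} has a Lipschitz solution on $[0,T_*]$, then every finite-energy weak solution with the same initial data coincides with it almost everywhere on $(0,T_*)\times\R^d$.
\end{theo}

These theorems turn results on the regularity of one solution into results on all weak solutions.

\begin{coro}\label{corC}
Assume \eqref{laws} and \eqref{data}.
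\begin{enumerate}
\item Under the hypotheses of \cite[Theorem 1.1]{Z1}, every finite-energy weak solution of \eqref{C} equals the solution constructed there, on its interval of existence. In particular, on this interval its density is bounded above and below, and the two fluids are separated by a $\cC^{1+\alpha}$ interface.
\item Let $d=2$ and $c_0\equiv1$. Under the hypotheses of the main theorem of \cite{Z2}, the global discontinuous solution constructed there is the only finite-energy weak solution.
\end{enumerate}
\end{coro}

\begin{coro}\label{corI}
Let $d=2$ and let $(\wt c,\wt\rho,\wt u)$ be a finite-energy weak solution of \eqref{I}. Assume that $\mu(\wt\rho,\wt c)(t)$ is $\alpha$-H\"older continuous on both sides of a simple closed $\cC^{1+\alpha}$ curve, with bounds uniform on $[0,T_*]$. Assume also that, for some $s\in(0,1)$,
\begin{equation}\label{hoff}
t^{\frac{1-s}2}\,\dot{\wt u},\quad t^{1-\frac s2}\,\nabla\dot{\wt u}\;\in L^2_{T_*}L^2.
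\end{equation}
Then it is the only finite-energy weak solution with its initial data.
\end{coro}

The global solutions of \cite{GG} have these properties. For those data, the weak solution of Lions is therefore unique for all times, and its interface remains $\cC^{1+\alpha}$.

\begin{rema}
\noindent
\begin{enumerate}
\item The data $\rho_0$ and $c_0$ are only measurable, and the pressure need not be monotone. Since the laws are only Borel in $c$, this variable can label any number of fluids.
\item The time weights in \eqref{hyp} allow rough initial velocities. For \eqref{I}, the excluded value $\theta=\frac12$ makes the condition on $\nabla\wt u$ scale invariant.
\item We do not construct weak solutions. They are known to exist for \eqref{I}, and for \eqref{C} with constant viscosities. For \eqref{C} with variable shear viscosity, we know of no published existence theorem for general data in the class of Definition \ref{weak}. Initial vacuum is not covered by our results.
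\end{enumerate}
\end{rema}

\begin{rema}[Idea of the proof]
We never compare $\mu(\rho,c)$ and $\mu(\wt\rho,\wt c)$ at the same point of space. We compare them on the same particle. The flow of $u$ is not Lipschitz, but it is Lipschitz on the set of particles along which the maximal function of $\nabla u$ stays under control. We extend it from this set to a bi-Lipschitz map $Y$, and we use $Y$ to move the Lipschitz solution onto the weak one. This produces a comparison velocity $U$. The relative energy inequality then bounds $\iint|\nabla(u-U)|^2$, up to absorbable terms, by the measure of the discarded set. Conversely, $U$ is Lipschitz whatever that set is, so a particle is discarded only if $\nabla(u-U)$ is large along its path. The discarded measure is thus a small multiple of the relative dissipation, and both vanish.

The Lipschitz estimate for flows on large sets is due to Crippa and De Lellis \cite{CDL}. Its use together with the superposition principle follows Bru\'e, Colombo and De Lellis \cite{BCD}. The extension step is a Lagrangian form of the Lipschitz truncation of Acerbi and Fusco \cite{AF}. The new point is to close the loop between the discarded set and the dissipation.
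\end{rema}

\subsection*{\emph{Outline of the paper}}
In Section \ref{sec2} we construct the map $Y$, for both systems at once. Theorem \ref{thC} is proved in Section \ref{sec3} and Theorem \ref{thI} in Section \ref{sec4}. The corollaries are derived in Section \ref{sec5}. Appendix \ref{app} contains the construction of the flow of a weak solution.

\section{Lagrangian coordinates for weak solutions}\label{sec2}

We fix a weak solution $(c,\rho,u)$ and a Lipschitz solution $(\wt c,\wt\rho,\wt u)$ of the same system, with the same data, and we write $m=\rho_0$. We work on $(0,T)$, with $T\leqslant\min\{1,T_*\}$ small. Constants $C$ may depend on the laws and on the norms of the two solutions on $[0,T_*]$, but never on $T$.

In the incompressible case, we increase $\theta$ slightly, so that \eqref{hyp} holds with a large finite $\gamma$. In both cases we set
\[
\kappa=\frac d{2\gamma}\in(0,1),\qquad \gamma'=\frac\gamma{\gamma-1},
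\]
and we note that $q>2\gamma'$. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{GN}
t^{-\theta(1-\kappa)}\norm{f}_{2\gamma'}\leqslant C\big(t^{-\theta}\norm f_2\big)^{1-\kappa}\norm{\nabla f}_2^{\kappa}\leqslant C\big(t^{-\theta}\norm f_2+\norm{\nabla f}_2\big).
\end{equation}
By \eqref{laws}, $\rho^\gamma\leqslant CH$ where $\rho$ is large. Hence, for both systems,
\begin{equation}\label{split}
\rho\in L^\infty_{T_*}(L^\infty+L^\gamma).
\end{equation}

\subsection{The two flows}
Since $\theta<\frac12$, we have $\nabla\wt u\in L^1_{T_*}L^\infty$, and the flow $\wt X$ of $\wt u$ is bi-Lipschitz. We set
\[
\wt v=\wt u\circ\wt X,\qquad a=\dpt\wt v=\dot{\wt u}\circ\wt X,\qquad \wt F=\nabla\wt X,\qquad \ell(t)=1+\norm{\nabla\wt v(t)}_\infty,
\]
where $\nabla$ of a vector field is its Jacobian matrix. Then $\wt\rho\circ\wt X=m/\det\wt F$ and $\wt c\circ\wt X=c_0$. For small $T$ we have $|\wt F-I|\leqslant\frac12$ in operator norm.

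We have $a\in L^1_{T_*}(L^2\cap L^q)$, and $\wt v(t)\in L^2\cap L^\infty$ for a.e.\ $t$. So $\wt v$ is bounded in $L^2\cap L^q$. It follows that $\norm{\wt v}_\infty^2\leqslant C\norm{\wt v}_d\norm{\nabla\wt v}_\infty\leqslant C\ell$. Therefore the quantity
\[
\eta=T^\theta+\norm{\ell}_{L^1(0,T)}+\norm{t^{\theta(1-\kappa)}\ell}_{L^2(0,T)}+\norm{t^\theta a}_{L^2_TL^q}+\norm{\wt v}_{L^2_TL^\infty}
\]
tends to $0$ with $T$. In the incompressible case we add to $\eta$ the two norms in \eqref{hyppi}, taken on $(0,T)$. Note that $\norm{t^{1/2}\ell}_{L^2(0,T)}\leqslant\norm{t^\theta\ell}_{L^2(0,T)}\leqslant\eta$.

We turn to the weak solution. Let $M$ be the Hardy--Littlewood maximal operator in $x$. We define $u(t,x)$ as the limit of the averages of $u(t)$ on small balls centered at $x$, and as $0$ where this limit does not exist. With $g=C_dM(\nabla u)$, the classical pointwise inequality for Sobolev functions (see \cite{Haj}) reads
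\begin{equation}\label{lusin}
|u(t,x)-u(t,x')|\leqslant\big(g(t,x)+g(t,x')\big)|x-x'|\qquad\text{for a.e.\ $t$ and all } x\neq x'.
\end{equation}
We call an absolutely continuous curve $\omega\colon[0,T_*]\to\R^d$ \emph{regular} if $\omega'(t)=u(t,\omega(t))$ a.e.\ and $\int_0^{T_*}g(t,\omega(t))\,dt<\infty$. By \eqref{lusin} and Gr\"onwall's lemma, two regular curves satisfy
\begin{equation}\label{bilip}
e^{-K(t)}|\omega_1(0)-\omega_2(0)|\leqslant|\omega_1(t)-\omega_2(t)|\leqslant e^{K(t)}|\omega_1(0)-\omega_2(0)|,\qquad K(t)=\sum_{i=1,2}\int_0^tg(\tau,\omega_i(\tau))\,d\tau.
\end{equation}
Let $\mathcal Y$ be the set of starting points of regular curves. For $y\in\mathcal Y$, let $X(\cdot,y)$ be the unique regular curve starting at $y$. Each map $X(t,\cdot)$ is injective. The next lemma is proved in Appendix \ref{app}.

\begin{lemm}\label{flow}
The set $\mathcal Y$ and the map $X$ are Borel. Let $0\leqslant\varrho\in L^2_\loc([0,T_*]\times\R^d)$ solve $\dpt\varrho+\dvg(\varrho u)=0$ with a bounded datum $\varrho_0$, and assume that $\varrho|u|^2\in L^1((0,T_*)\times\R^d)$. Then $\varrho_0=0$ a.e.\ outside $\mathcal Y$, and for a.e.\ $t$ the measure $\varrho(t)\,dx$ is the image of $\varrho_0\,dy$ under $X(t,\cdot)$.
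\end{lemm}

Taking $\varrho=\rho$ and $\varrho=\rho c$, we find that $\mathcal Y$ has full measure and that
\begin{equation}\label{push}
\rho(t)\,dx=X(t)_\#(m\,dy),\qquad c(t,X(t,y))=c_0(y)\quad\text{a.e.}
\end{equation}
For \eqref{I} we may also take $\varrho=1$. Then $X(t)$ preserves the Lebesgue measure and $\rho_*\leqslant\rho\leqslant\rho^*$.

\subsection{Statement of the main proposition}

\begin{prop}\label{main}
For $T$ small enough, there exist measurable sets $\cG_t\subset\R^d$, with complements $\cB_t$, and a map
\[
Y(t,y)=y+\int_0^tV(\tau,y)\,d\tau,\qquad F=\nabla Y,\qquad J=\det F,
\]
with the following properties.
\begin{enumerate}
\item We have $|F-I|\leqslant\frac12$. In particular, $Y(t)$ is a bi-Lipschitz homeomorphism of $\R^d$.
\item For a.e.\ $t$, the following identities hold a.e.\ on $\cG_t$:
\begin{equation}\label{good}
\rho\circ Y=m/J,\qquad c\circ Y=c_0,\qquad V=u\circ Y,\qquad \nabla V=\nabla(u\circ Y).
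\end{equation}
Moreover, the set $E_t=Y(t,\cB_t)$ satisfies $\int_{E_t}\rho\,dx=\int_{\cB_t}m\,dy$.
\item Define
\[
U=\wt v\circ Y^{-1},\qquad w=u-U,\qquad \zeta=V-\wt v,\qquad b(t)=|\cB_t|,\qquad \cD=\int_0^T\big(\norm{\nabla w}_2^2+t^{-2\theta}\norm{\sqrt\rho\,w}_2^2\big)dt.
\]
Then $\cD\leqslant C$, and
\begin{gather}
b(t)\leqslant Ct^{2\theta}\cD,\label{bad}\\
\int_0^T\big(\norm{\nabla\zeta}_2^2+t^{-2\theta}\norm{\zeta}_2^2\big)dt\leqslant C\cD,\qquad \norm{F(t)-\wt F(t)}_2\leqslant Ct^{1/2}\cD^{1/2}.\label{zeta}
\end{gather}
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{main}}
We take $T$ so small that $\int_0^Tt^{-2\theta}dt<1$.

\medskip\noindent\textbf{Step 1: The good particles.}
For $y\in\mathcal Y$ we set
\[
\Lambda(t,y)=\big(t^{2\theta}g^2+|u|^2\big)(t,X(t,y)),\qquad \cG(t)=\Big\{y\in\mathcal Y\colon\int_0^t\Lambda(\tau,y)\,d\tau\leqslant1\Big\}.
\]
Let $t_k=2^{-k}T$ and $I_k=(t_{k+1},t_k]$, for $k\geqslant0$. For $t\in I_k$ we define $\cG_t=\cG(t_k)$. These sets decrease as $t$ increases. They depend on $u$ only.

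\medskip\noindent\textbf{Step 2: Extension of the flow.}
Let $v(t,y)=u(t,X(t,y))$. If $y\in\cG(t_k)$, the Cauchy--Schwarz inequality gives $\int_0^{t_k}g(t,X(t,y))\,dt\leqslant1$. By \eqref{lusin} and \eqref{bilip}, for $y,y'\in\cG(t_k)$,
\[
\norm{v(\cdot,y)}_{L^2(I_k)}\leqslant1,\qquad \norm{v(\cdot,y)-v(\cdot,y')}_{L^2(I_k)}\leqslant Ct_k^{-\theta}|y-y'|.
\]
Thus $y\mapsto v(\cdot,y)$ is a Lipschitz map from $\cG(t_k)$ into the unit ball of the Hilbert space $L^2(I_k;\R^d)$. We extend it to $\R^d$ by Kirszbraun's theorem, and we compose it with the projection onto that ball. If $\cG(t_k)$ is empty, we take the zero map. Doing this for every $k$, we obtain a measurable function $V$ on $(0,T)\times\R^d$, equal to $v$ on $I_k\times\cG(t_k)$, such that for a.e.\ $y$
\begin{equation}\label{Vbound}
\int_{I_k}\big(|\nabla V(t,y)|^2+t^{-2\theta}|V(t,y)|^2\big)dt\leqslant Ct_k^{-2\theta}.
\end{equation}
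The Lipschitz constant of $Y(t)-\mathrm{id}$ is at most $C\sum_kt_k^{1/2-\theta}\leqslant CT^{1/2-\theta}$. This proves (1) for small $T$.

If $y\in\cG_t$, then $y\in\cG_\tau$ for all $\tau\leqslant t$, so $Y(t,y)=X(t,y)$. This gives $V=u\circ Y$ on $\cG_t$. For a.e.\ $t$ both sides belong to $H^1_\loc$, so their gradients agree a.e.\ on $\cG_t$. Since $X(t)$ is injective, \eqref{push} shows that $\int_{Y(t,A)}\rho=\int_Am$ for every Borel set $A\subset\cG_t$. It also shows that the mass in $E_t=\R^d\setminus X(t,\cG_t)$ is that of $\cB_t$. This proves (2).

\medskip\noindent\textbf{Step 3: Measure of the bad set.}
By (1), and regardless of the size of $\cB_t$,
\begin{equation}\label{Ubound}
\norm{\nabla U}_\infty\leqslant2\ell,\qquad\norm U_\infty=\norm{\wt v}_\infty,\qquad\norm U_{L^2_TH^1}+\norm U_{L^\infty_T(L^2\cap L^q)}\leqslant C.
\end{equation}
In view of \eqref{split}, $\sqrt\rho\,U$ is bounded in $L^2$. Hence $\cD\leqslant C$.

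Because $\rho$ may be unbounded, we stop each particle at the time
\[
S(y)=\sup\Big\{t\leqslant T\colon\int_0^tg(\tau,X(\tau,y))\,d\tau\leqslant1\Big\}.
\]
By \eqref{bilip}, the inverse of $X(\tau,\cdot)$ restricted to $\{S\geqslant\tau\}$ is $e^2$-Lipschitz. Hence, for $f\geqslant0$,
\begin{equation}\label{compress}
\int_{\{S\geqslant\tau\}}f(X(\tau,y))\,dy\leqslant e^{2d}\int f\,dx.
\end{equation}
Let $y\in\mathcal Y\setminus\cG(t)$. We claim that $\int_0^{\min\{t,S(y)\}}\Lambda\,d\tau\geqslant1$. This is clear if $S(y)\geqslant t$. Otherwise $\int_0^{S(y)}g(\tau,X)\,d\tau=1$, because $g$ is integrable along the curve, and the claim follows from the Cauchy--Schwarz inequality.

Now $g\leqslant C\ell+CM(\nabla w)$ and $|u|\leqslant\norm{\wt v}_\infty+|w|$, by \eqref{Ubound}. For a.e.\ such $y$ we therefore have
\[
1\leqslant C\eta^2+C\int_0^{\min\{t,S(y)\}}\big(\tau^{2\theta}M(\nabla w)^2+|w|^2\big)(\tau,X(\tau,y))\,d\tau.
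\]
We choose $T$ so that $C\eta^2\leqslant\frac12$, and we integrate in $y$. For the first term we use \eqref{compress} and the maximal inequality in $L^2$. For the second one we use \eqref{push} and $m\geqslant\rho_*$. The result is
\begin{equation}\label{bad2}
|\R^d\setminus\cG(t)|\leqslant C\int_0^t\tau^{2\theta}\,\mathfrak d(\tau)\,d\tau,\qquad \mathfrak d(\tau)=\norm{\nabla w}_2^2+\tau^{-2\theta}\norm{\sqrt\rho\,w}_2^2.
\end{equation}
Since $t_k\leqslant2t$ on $I_k$, this implies \eqref{bad}.

\medskip\noindent\textbf{Step 4: Estimates for $\zeta$.}
On $\cG_t$ we have $\zeta=w\circ Y$ and $\nabla\zeta=\nabla(w\circ Y)$, and $\rho\circ Y$ is bounded below. So these sets contribute at most $C\cD$ to the integral in \eqref{zeta}. The function $\wt v$ satisfies \eqref{Vbound} as well. By \eqref{bad2}, the sets $\cB_t$ contribute at most
\[
C\sum_kt_k^{-2\theta}|\R^d\setminus\cG(t_k)|\leqslant C\int_0^T\Big(\sum_{k\colon t_k\geqslant\tau}t_k^{-2\theta}\Big)\tau^{2\theta}\,\mathfrak d(\tau)\,d\tau\leqslant C\cD.
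\]
The last bound in \eqref{zeta} follows from $F(t)-\wt F(t)=\int_0^t\nabla\zeta\,d\tau$. \qed

\subsection{Material derivative of the comparison velocity}
We write $D_t=\dpt+u\cdot\nabla$ and $\cof F=JF^{-T}$.

\begin{lemm}\label{lemU}
We have $U\in W^{1,1}((0,T),L^2\cap L^{2\gamma'})$, $U(0)=u_0$, and
\begin{equation}\label{DtU}
D_tU=a\circ Y^{-1}+\big((w-\zeta\circ Y^{-1})\cdot\nabla\big)U.
\end{equation}
Moreover, for every $\phi\in L^2_TH^1$,
\begin{equation}\label{inertia}
\int_0^T\Big|\int\rho\,\phi\cdot(a\circ Y^{-1})\,dx-\int m\,a\cdot(\phi\circ Y)\,dy\Big|\,dt\leqslant C\eta\,\cD^{1/2}\norm\phi_{L^2_TH^1}.
\end{equation}
\end{lemm}

\begin{proof}
Let $u^Y=V\circ Y^{-1}=U+\zeta\circ Y^{-1}$. For $\varphi\in\cC_c^\infty(\R^d)$ we have $\int U\varphi\,dx=\int\wt v\,\varphi(Y)J\,dy$. The last integrand is absolutely continuous in $t$ for a.e.\ $y$, and $\dpt J=\cof F:\nabla V$. Hence
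\[
\frac d{dt}\int U\varphi\,dx=\int\big((a\circ Y^{-1})\varphi+U\dvg(\varphi\,u^Y)\big)dx.
\]
This means that $\dpt U=a\circ Y^{-1}-(u^Y\cdot\nabla)U$, which is \eqref{DtU}. The right-hand side belongs to $L^1_T(L^2\cap L^{2\gamma'})$, by \eqref{hyp}, \eqref{Ubound}, \eqref{GN} and \eqref{zeta}. The same formula for $\int U\varphi\,dx$ gives $U(0)=u_0$.

In \eqref{inertia}, the contributions of $\cG_t$ and $Y(t,\cG_t)$ cancel, by \eqref{good}. What remains is at most $C\int_{E_t}(1+\rho)|\phi|\,|a\circ Y^{-1}|$. By Proposition \ref{main} and \eqref{split}, the norms of $1+\rho$ in $L^1(E_t)$ and in $L^\gamma(E_t)$ are at most $Cb(t)$ and $C$, respectively. Define $r$ by $\frac12+\frac1{2\gamma}+\frac1q+\frac1r=1$. Then $\frac12-\frac1d<\frac1r<\frac12$, so $H^1\subset L^r$. H\"older's inequality bounds the integral by $Cb(t)^{1/2}\norm a_q\norm\phi_{H^1}$, and we conclude with \eqref{bad}.
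\end{proof}

\section{Study of the compressible system}\label{sec3}

\subsection{Proof of Theorem \ref{thC} in the whole space}
For matrices $G,L$ with $|G-I|\leqslant\frac12$, we introduce the Lagrangian stress
\[
\cS(y,G,L)=\Big[\SSS\Big(\frac{m}{\det G},c_0,LG^{-1}\Big)-p\Big(\frac m{\det G},c_0\Big)I\Big]\cof G.
\]
The variable $y$ enters only through $m(y)$ and $c_0(y)$. The assumptions on the laws give
\begin{equation}\label{Slip}
|\cS(y,G,L)|\leqslant C(1+|L|),\qquad|\cS(y,G,L)-\cS(y,G',L)|\leqslant C(1+|L|)\,|G-G'|.
\end{equation}
Since $p(m,c_0)\in L^2$, we have $\cS(y,\wt F,\nabla\wt v)\in L^2_TL^2$. The momentum equation of the Lipschitz solution becomes
\begin{equation}\label{strongeq}
\int m\,a\cdot z\,dy=-\int\cS(y,\wt F,\nabla\wt v):\nabla z\,dy\qquad\text{for a.e.\ $t$ and all }z\in H^1.
\end{equation}
We shall prove that the following finite quantity vanishes:
\[
\cN=\operatorname*{ess\,sup}_{0<t<T}\big(\norm{\sqrt\rho\,w}_2^2+\cH(t)\big)+\int_0^T\norm{\nabla w}_2^2\,dt,\qquad\text{where}\quad\cH(t)=\int_{E_t}|H(\rho,c)|\,dx.
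\]
Clearly $\cD\leqslant C\cN$. The density is bounded below outside $E_t$, and $|E_t|\leqslant C$. Hence
\[
\norm w_2^2\leqslant C\norm{\sqrt\rho\,w}_2^2+C\norm w_4^2\leqslant C\norm{\sqrt\rho\,w}_2^2+C\norm w_2^{2-d/2}\norm{\nabla w}_2^{d/2}.
\]
By Young's inequality, $\norm w_{L^2_TH^1}^2\leqslant C\cN$.

\medskip\noindent\textbf{Step 1: Relative kinetic energy.}
Let $p_Y=p(m/J,c_0)$. Since $|p_Y-p(m,c_0)|\leqslant C|F-I|$, we have $p_Y\in L^\infty_TL^2$. Outside $E_t$ we have $p(\rho,c)=p_Y\circ Y^{-1}$, and on $E_t$ we have $|p(\rho,c)|\leqslant C(1+|H|)$. Together with \eqref{split}, this gives
\[
p(\rho,c)\in L^\infty_T(L^2+L^1),\quad\rho u\in L^\infty_T\big(L^2+L^{\frac{2\gamma}{\gamma+1}}\big),\quad\rho u\otimes u\in L^\infty_TL^1,\quad\SSS(\rho,c,\nabla u)\in L^2_TL^2.
\]
On the other hand, $\nabla U\in L^1_TL^\infty\cap L^2_TL^2$ and $U\in W^{1,1}((0,T),L^2\cap L^{2\gamma'})$. After mollification and cut-off, we may therefore test the momentum equation with $U$ and the mass equation with $\frac12|U|^2$. For a.e.\ $t$,
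\begin{align*}
\Big[\int\rho u\cdot U\Big]_0^t&=\int_0^t\!\!\int\big(\rho u\cdot D_tU+p\dvg U-\SSS(\rho,c,\nabla u):\nabla U\big),\\
\Big[\int\frac12\rho|U|^2\Big]_0^t&=\int_0^t\!\!\int\rho U\cdot D_tU.
\end{align*}
We combine these identities with \eqref{energy}. We use $w(0)=0$ and Korn's inequality $\int\SSS(\rho,c,\nabla w):\nabla w\geqslant\mu_*\norm{\nabla w}_2^2$, and we obtain
\begin{equation}\label{rel}
\frac12\norm{\sqrt\rho\,w(t)}_2^2+\Big[\int H(\rho,c)\Big]_0^t+\mu_*\int_0^t\norm{\nabla w}_2^2\leqslant-\int_0^t\!\!\int\big(\rho w\cdot D_tU+\SSS(\rho,c,\nabla U):\nabla w+p\dvg U\big).
\end{equation}

\medskip\noindent\textbf{Step 2: Potential energy.}
Let $h(t,y)=J\,H(m/J,c_0)$. Since $\rho\,\partial_\rho H-H=p$, we have
\begin{equation}\label{dth}
\dpt h=-p_Y\cof F:\nabla V\in L^1((0,T)\times\R^d),\qquad h(0)=H(\rho_0,c_0).
\end{equation}
By \eqref{good}, the integral of $H(\rho,c)$ outside $E_t$ equals $\int_{\cG_t}h\,dy$. The function $h$ is bounded, and $H\geqslant-C_0$. Hence
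\begin{equation}\label{pot}
\Big[\int H(\rho,c)\Big]_0^t\geqslant\cH(t)-Cb(t)-\int_0^t\!\!\int p_Y\cof F:\nabla V\,dy.
\end{equation}

\medskip\noindent\textbf{Step 3: Cancellation on the good set.}
Let $z=w\circ Y$, so that $\norm{\nabla z}_2\leqslant C\norm{\nabla w}_2$. We insert \eqref{pot} and \eqref{DtU} in \eqref{rel}, and we use \eqref{strongeq} with this $z$. We get
\begin{equation}\label{rel2}
\frac12\norm{\sqrt\rho\,w(t)}_2^2+\cH(t)+\mu_*\int_0^t\norm{\nabla w}_2^2\leqslant Cb(t)+\int_0^t(R_1+R_2+R_3),
\end{equation}
where
\begin{align*}
R_1&=\int m\,a\cdot z\,dy-\int\rho\,w\cdot(a\circ Y^{-1})\,dx,\\
R_2&=-\int\rho\,w\cdot\big((w-\zeta\circ Y^{-1})\cdot\nabla\big)U\,dx,\\
R_3&=\int\big(\cS(y,\wt F,\nabla\wt v):\nabla z+p_Y\cof F:\nabla V\big)dy-\int\big(\SSS(\rho,c,\nabla U):\nabla w+p\dvg U\big)dx.
\end{align*}
In the last integral we set $x=Y(t,y)$. We have $(\nabla U)\circ Y=\nabla\wt v\,F^{-1}$ and $(\nabla w)\circ Y=\nabla z\,F^{-1}$. On $\cG_t$, the identities \eqref{good} hold and $\nabla V-\nabla\wt v=\nabla z$. So the total integrand of $R_3$ on $\cG_t$ is
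\[
\big(\cS(y,\wt F,\nabla\wt v)-\cS(y,F,\nabla\wt v)\big):\nabla z.
\]
The two stresses are evaluated at the same label $y$. This is why no regularity of $\rho_0$ or $c_0$ is needed. On $\cB_t$, by \eqref{laws}, the integrand is at most $C\ell\,(1+|\nabla z|+|\nabla\zeta|+|H(\rho,c)|\circ Y)$ in absolute value. In view of \eqref{Slip},
\[
|R_3|\leqslant C\ell\big(\norm{F-\wt F}_2+b^{1/2}\big)\big(\norm{\nabla w}_2+\norm{\nabla\zeta}_2\big)+C\ell\,(b+\cH).
\]

\medskip\noindent\textbf{Step 4: Closing the estimate.}
By \eqref{bad} and \eqref{zeta}, we have $\norm{F-\wt F}_2+b^{1/2}\leqslant Ct^\theta\cN^{1/2}$. Therefore
\[
b(t)+\int_0^T|R_3|\leqslant C\big(T^{2\theta}+\norm{t^\theta\ell}_{L^2(0,T)}+\norm\ell_{L^1(0,T)}\big)\cN\leqslant C\eta\,\cN.
\]
By \eqref{inertia}, $\int_0^T|R_1|\leqslant C\eta\,\cN$. Finally, $w-\zeta\circ Y^{-1}$ vanishes outside $E_t$, so
\[
|R_2|\leqslant C\ell\,\norm{\sqrt\rho\,w}_2\big(\norm{\sqrt\rho\,w}_2+\norm\rho_{L^\gamma(E_t)}^{1/2}\norm\zeta_{2\gamma'}\big).
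\]
Using \eqref{GN} and \eqref{zeta}, we find
\[
\int_0^T|R_2|\leqslant C\big(\norm\ell_{L^1(0,T)}+\norm{t^{\theta(1-\kappa)}\ell}_{L^2(0,T)}\big)\cN\leqslant C\eta\,\cN.
\]
Thus \eqref{rel2} yields $\cN\leqslant C\eta\,\cN$, and $\cN=0$ for small $T$. By Proposition \ref{main}, $b=0$ and $\zeta=0$. Hence $Y=\wt X$, and \eqref{good} gives $(c,\rho,u)=(\wt c,\wt\rho,\wt u)$ a.e.\ on $(0,T)\times\R^d$.

\medskip\noindent\textbf{Step 5: Continuation.}
Let $(0,T_1)$ be the largest interval on which the two solutions agree, and suppose that $T_1<T_*$. The identities \eqref{strongeq} and \eqref{dth} hold along $\wt X$ on all of $[0,T_*]$. Taking $z=\wt v$, we see that the Lipschitz solution satisfies \eqref{energy} with equality. We also see that its value at time $T_1$ satisfies \eqref{data}.

We subtract the weak formulation and the energy equality of the Lipschitz solution on $[0,T_1]$ from those of $(c,\rho,u)$. This shows that $(c,\rho,u)$ is a finite-energy weak solution on $[T_1,T_*]$ with data $(\wt c,\wt\rho,\wt u)(T_1)$. Condition \eqref{hyp} persists when the origin of time is moved to $T_1$. Steps 1--4 then extend the equality beyond $T_1$, which is a contradiction. \qed

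\subsection{Bounded domains}
Let $\Omega$ be a bounded Lipschitz domain. We extend $\rho,u,\wt u$ by zero, and we take the sets $\cG_t$ and $\cB_t=\Omega\setminus\cG_t$ inside $\Omega$. Lemma \ref{flow} shows that a.e.\ $y\in\Omega$ belongs to $\mathcal Y$.

For $x\in\Omega$, the complement of $\Omega$ fills a fixed fraction of the ball $B(x,2\dist(x,\Omega^c))$. By Poincar\'e's inequality, after enlarging $C_d$ we have $|u(t,x)|\leqslant g(t,x)\dist(x,\Omega^c)$. For $y\in\cG(t_k)$, Gr\"onwall's lemma then gives
\[
\dist(X(t,y),\Omega^c)\leqslant e\dist(y,\Omega^c)\quad\text{for }t\leqslant t_k,\qquad\norm{v(\cdot,y)}_{L^2(I_k)}\leqslant Ct_k^{-\theta}\dist(y,\Omega^c).
\]
In Step 2 of the proof of Proposition \ref{main}, we may thus set $v=0$ on $\Omega^c$ before extending. Then $Y(t)$ is the identity on $\Omega^c$ and maps $\Omega$ onto itself. So $z\in H^1_0(\Omega)$, and $U$ vanishes outside $\Omega$. Since $|U|\leqslant2\ell\dist(\cdot,\Omega^c)$, cutting off $U$ near $\partial\Omega$ keeps its gradient bounded by $C\ell$. Hence $U$ is an admissible test function. The rest of the proof is unchanged, with all integrals taken over $\Omega$. \qed

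\section{Study of the incompressible system}\label{sec4}

We now prove Theorem \ref{thI}. The density is bounded above and below. The new difficulty is that $U$ is not divergence-free. Let $\mathcal Q=\nabla\Delta^{-1}\dvg$, and set
\[
\Psi=\mathcal QU,\qquad W=U-\Psi,\qquad w_\sigma=u-W=w+\Psi,\qquad\cN=\operatorname*{ess\,sup}_{0<t<T}\norm{w_\sigma}_2^2+\int_0^T\norm{\nabla w_\sigma}_2^2\,dt.
\]

\medskip\noindent\textbf{Step 1: Estimates for $\Psi$.}
Let $B=\cof F-\cof\wt F$, so that $|B|\leqslant C|F-\wt F|$. By Piola's identity, the rows of $B$ are divergence-free. Since $\dvg\wt u=0$, we have $\cof\wt F:\nabla\wt v=0$, and so
\[
(\dvg U)\circ Y=J^{-1}B:\nabla\wt v.
\]
The matrix $F-\wt F$ is bounded in $L^2\cap L^\infty$. The Calder\'on--Zygmund inequality and \eqref{zeta} give
\begin{equation}\label{Psi1}
\norm{\nabla\Psi}_2\leqslant C\ell\,t^{1/2}\cD^{1/2},\qquad\norm{\nabla\Psi}_{2\gamma}\leqslant C\ell.
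\end{equation}
For $\varphi\in\cC_c^\infty(\R^d)$, an integration by parts yields
\begin{equation}\label{Psiweak}
\int\Psi\cdot\nabla\varphi\,dx=\int U\cdot\nabla\varphi\,dx=\int\wt v\cdot B\,\nabla(\varphi\circ Y)\,dy.
\end{equation}
Hence $\norm\Psi_2\leqslant C\norm{\wt v}_\infty t^{1/2}\cD^{1/2}$. Since $w=w_\sigma-\Psi$, it follows that $\cD\leqslant C\cN+C\eta^2\cD$. For small $T$ we conclude that
\begin{equation}\label{DN}
\cD\leqslant C\cN.
\end{equation}

Next, we differentiate \eqref{Psiweak} in time. The derivative of $\varphi\circ Y$ is $V\cdot(\nabla\varphi)\circ Y$, and we integrate the corresponding term by parts:
\[
\frac d{dt}\int\Psi\cdot\nabla\varphi\,dx=\int\Big(a\cdot B\,\nabla(\varphi\circ Y)+\wt v\cdot\dpt B\,\nabla(\varphi\circ Y)-(B:\nabla\wt v)\,V\cdot(\nabla\varphi)\circ Y\Big)dy.
\]
We have $|\dpt B|\leqslant C(|\nabla\zeta|+\ell|F-\wt F|)$ and $V=\wt v+\zeta$. Therefore $\dpt\Psi=\mathcal Q(f_1+f_2)$, with
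\[
|f_1|\circ Y\leqslant C|a|\,|F-\wt F|,\qquad|f_2|\circ Y\leqslant C\big(|\wt v|\,|\nabla\zeta|+\ell\,|\wt v|\,|F-\wt F|+\ell\,|\zeta|\big).
\]
By \eqref{zeta} and the definition of $\eta$,
\[
\norm{f_1}_{L^2_TL^{2q/(q+2)}}+\norm{f_2}_{L^1_TL^2}\leqslant C\eta\,\cD^{1/2}.
\]
The operator $\mathcal Q$ is bounded on both Lebesgue spaces, and $H^1\subset L^{2q/(q-2)}$ because $q>d$. Thus
\begin{equation}\label{Psi2}
\int_0^T\Big|\int\rho\,w_\sigma\cdot\dpt\Psi\Big|\leqslant C\eta\,\cN.
\end{equation}
For the convective part we write $u=U+w$. By \eqref{Psi1} and \eqref{GN},
\begin{equation}\label{Psi3}
\int_0^T\Big|\int\rho\,w_\sigma\cdot(u\cdot\nabla)\Psi\Big|\leqslant C\cN^{1/2}\int_0^T\big(\norm{\wt v}_\infty\norm{\nabla\Psi}_2+\norm w_{2\gamma'}\norm{\nabla\Psi}_{2\gamma}\big)\leqslant C\eta\,\cN.
\end{equation}

\medskip\noindent\textbf{Step 2: The equation of the Lipschitz solution.}
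For $|G-I|\leqslant\frac12$, let
\[
\cS(y,G,L)=\mu(m,c_0)\big(LG^{-1}+(LG^{-1})^T\big)\cof G.
\]
This stress satisfies \eqref{Slip}. Let $\phi\in\cC_c^\infty(\R^d)$ be divergence-free and let $z=\phi\circ Y$. Then $\cof F:\nabla z=0$. The momentum equation of the Lipschitz solution gives
\[
\int\big(m\,a\cdot z+\cS(y,\wt F,\nabla\wt v):\nabla z\big)dy=\int(\wt\pi\circ\wt X)\cof\wt F:\nabla z\,dy=-\int(\wt\pi\circ\wt X)\,B:\nabla z\,dy.
\]
We split $\wt\pi$ as in \eqref{hyppi}. The term with $\pi_2$ equals $\int z\cdot B\,\nabla(\pi_2\circ\wt X)\,dy$. Hence
\begin{equation}\label{strongI}
\Big|\int\big(m\,a\cdot z+\cS(y,\wt F,\nabla\wt v):\nabla z\big)dy\Big|\leqslant C\big(\norm{\pi_1}_\infty+\norm{\nabla\pi_2}_q\big)\norm{F-\wt F}_2\norm\phi_{H^1}.
\end{equation}
By density, this holds for every divergence-free $\phi\in H^1$.

\medskip\noindent\textbf{Step 3: Closing the estimate.}
The field $W$ is divergence-free and $W(0)=u_0$. By Lemma \ref{lemU} and \eqref{Ubound},
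\[
W\in W^{1,1}((0,T),L^2)\cap L^2_TH^1,\qquad t^{\theta(1-\kappa)}\nabla W\in L^2_TL^{2\gamma}.
\]
By \eqref{GN}, both $u$ and $W$ are in $L^\infty_TL^2$, and their products with $t^{-\theta(1-\kappa)}$ are in $L^2_TL^{2\gamma'}$. So $\rho|u|(|u|+|W|)|\nabla W|$ is integrable. After approximation by smooth divergence-free fields, $W$ and $\frac12|W|^2$ are admissible test functions. As in \eqref{rel}, with $\mu=\mu(\rho,c)$, we get
\[
\frac12\norm{\sqrt\rho\,w_\sigma(t)}_2^2+\mu_*\int_0^t\norm{\nabla w_\sigma}_2^2\leqslant-\int_0^t\!\!\int\big(\rho\,w_\sigma\cdot D_tW+2\mu\,\D W:\nabla w_\sigma\big).
\]
We write $W=U-\Psi$ on the right-hand side. By \eqref{Psi1}, \eqref{Psi2} and \eqref{Psi3}, the terms with $\Psi$ contribute at most $C\eta\,\cN$. The second term of \eqref{DtU} contributes at most
\[
C\cN^{1/2}\int_0^T\ell\,\big(\norm w_2+\norm\zeta_2\big)\leqslant C\eta\,\cN.
\]
For the term $a\circ Y^{-1}$ we apply \eqref{inertia}, and then \eqref{strongI}, with $\phi=w_\sigma$ and $z=w_\sigma\circ Y$. Up to errors bounded by $C\eta\,\cN$, what remains is the time integral of
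\[
\int\cS(y,\wt F,\nabla\wt v):\nabla z\,dy-\int2\mu\,\D U:\nabla w_\sigma\,dx.
\]
On $\cG_t$ we have $J=1$ and $\mu\circ Y=\mu(m,c_0)$. After the change of variables $x=Y(t,y)$, the integrand there is $(\cS(y,\wt F,\nabla\wt v)-\cS(y,F,\nabla\wt v)):\nabla z$. On $\cB_t$ it is bounded by $C\ell|\nabla z|$. The expression is therefore at most
\[
C\ell\big(\norm{F-\wt F}_2+b^{1/2}\big)\norm{\nabla w_\sigma}_2,
\]
and its time integral is at most $C\eta\,\cN$.

Altogether $\cN\leqslant C\eta\,\cN$. For small $T$ we get $\cN=0$, and then $\cD=0$ by \eqref{DN}. By Proposition \ref{main}, the two solutions agree on $(0,T)$. Testing its momentum equation with $\wt u$ shows that the Lipschitz solution satisfies the energy equality. We conclude as in Step 5 of Section \ref{sec3}. \qed

\section{Proof of the corollaries}\label{sec5}

In each case we check that the given solution satisfies Definition \ref{strong}. We drop the tildes and set $\sigma(t)=\min\{1,t\}$. We write $\cC^\alpha_{pw}$ for the space of bounded functions that are $\alpha$-H\"older continuous on both sides of the interface. The interfaces below are uniformly $\cC^{1+\alpha}$ on $[0,T_*]$. Interpolation on each side therefore gives
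\begin{equation}\label{interp}
\norm f_\infty\leqslant C\norm f_s+C\norm f_s^{1-\nu}\norm f_{\cC^\alpha_{pw}}^\nu,\qquad\nu=\frac d{d+s\alpha}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{corC}]
(1) The solution of \cite[Theorem 1.1]{Z1} has $u\in L^\infty_{T_*}H^1$, a density bounded above and below, and
\[
\nabla u\in L^\infty_{T_*}L^6,\qquad\sigma^{r/4}\nabla u\in L^4_{T_*}\cC^\alpha_{pw},\qquad\dot u\in L^2_{T_*}H^1,\qquad\sigma^{d/4}\nabla\dot u\in L^{8/d}_{T_*}L^4.
\]
Here $r$ is one of the numbers $\frac13$, $\frac9{14}$, $2\alpha$, $\frac23(5\alpha-1)$, so $r<1+4\alpha$. We use \eqref{interp} with $s=6$, together with
\begin{equation}\label{holder}
\int_0^{T_*}\sigma^{2\beta}\norm{\nabla u}_{\cC^\alpha_{pw}}^{2\nu}\leqslant\Big(\int_0^{T_*}\sigma^r\norm{\nabla u}_{\cC^\alpha_{pw}}^4\Big)^{\frac\nu2}\Big(\int_0^{T_*}\sigma^{\frac{4\beta-r\nu}{2-\nu}}\Big)^{1-\frac\nu2}.
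\end{equation}
For $\beta=0$ the right-hand side is finite, because $r<\frac2\nu-1=1+\frac{12\alpha}d$. Hence $\nabla u\in L^2_{T_*}L^\infty$.

If $d=2$, then $\dot u\in L^2_{T_*}L^q$ for every finite $q\geqslant2$, and \eqref{hyp} holds for $q$ large. If $d=3$, the inequality $\norm{\dot u}_\infty\leqslant C\norm{\nabla\dot u}_2^{1/3}\norm{\nabla\dot u}_4^{2/3}$ gives $\sigma^{1/2}\dot u\in L^{12/5}_{T_*}L^\infty$. So \eqref{hyp} holds with $q=\infty$ and any $\theta\in(\frac5{12},\frac12)$.

(2) For every $T_*$, the solution of \cite{Z2} has $u\in L^\infty_{T_*}H^1$, a density bounded above and below, and
\[
\sigma^{\frac{1+2\alpha}4}\nabla u\in L^4_{T_*}\cC^\alpha_{pw},\qquad\dot u\in L^2_{T_*}L^2,\qquad\sigma^{1/2}\nabla\dot u\in L^2_{T_*}L^2.
\]
We use \eqref{interp} with $s=2$, and \eqref{holder} with $r=1+2\alpha=\frac2\nu-1$. This gives $\sigma^\beta\nabla u\in L^2_{T_*}L^\infty$ for every $\beta>0$. Moreover, the inequality
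\begin{equation}\label{GN2}
\norm{\dot u}_q\leqslant C\norm{\dot u}_2^{2/q}\norm{\nabla\dot u}_2^{1-2/q},\qquad2<q<\infty,
\end{equation}
gives $\sigma^{\frac12-\frac1q}\dot u\in L^2_{T_*}L^q$. So \eqref{hyp} holds with $q>2\gamma'$ and $\theta=\frac12-\frac1q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corI}]
By Lemma \ref{flow}, the density is bounded above and below. By \eqref{hoff} and \eqref{GN2}, $t^\theta\dot u\in L^2_{T_*}(L^2\cap L^q)$ with $\theta=1-\frac s2-\frac1q$. We choose $q>2$ so close to $2$ that $\theta<\frac12$. The pressure is $\pi_1+\pi_2$, with
\[
\pi_1=\Delta^{-1}\dvg\dvg(2\mu\D u),\qquad\nabla\pi_2=-\mathcal Q(\rho\dot u).
\]
Thus $\norm{\pi_1}_2\leqslant C\norm{\nabla u}_2$ and $\norm{\nabla\pi_2}_q\leqslant C\norm{\dot u}_q$. Since $\dvg(\nabla u^T)=0$, the pair $(u,\pi_1)$ solves
\[
\dvg\big(2\mu\D u-\mu_*\nabla u^T\big)-\nabla\pi_1=(I-\mathcal Q)(\rho\dot u),\qquad\dvg u=0.
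\]
This is a Stokes system with a strongly elliptic, piecewise H\"older tensor and a $\cC^{1+\alpha}$ interface. On each ball, the right-hand side is the divergence of a field $G\in\cC^{1-2/q}$ of norm at most $C\norm{\dot u}_q$.

For such systems, Choi, Dong and Xu \cite{CDX} proved that the $L^\infty$ norm of $(\nabla u,\pi_1)$ on a ball is controlled by its $L^1$ norm and by the H\"older norm of $G$ on the doubled ball. Applying this on all unit balls, we find
\[
\norm{\nabla u}_\infty+\norm{\pi_1}_\infty\leqslant C\big(\norm{\nabla u}_2+\norm{\dot u}_q\big).
\]
Hence \eqref{hyp} and \eqref{hyppi} hold, and Theorem \ref{thI} applies.
\end{proof}

\appendix
\section{The flow of a weak solution}\label{app}

We use the superposition principle \cite[Theorem 8.2.1]{AGS}, in the following form. Let $(\varrho_t)$ be a weakly continuous family of nonnegative measures of constant finite mass. Assume that it solves the continuity equation with a Borel field $\mathbf b$, and that $\iint|\mathbf b|^2d\varrho_t\,dt<\infty$. Then there is a finite measure on $\cC([0,T_*],\R^d)$, carried by integral curves of $\mathbf b$, whose marginal at each time $t$ is $\varrho_t$. Our densities have infinite mass, so we first localize.

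\begin{proof}[Proof of Lemma \ref{flow}]
The regular curves form a Borel subset of $\cC([0,T_*],\R^d)$, on which $\omega\mapsto\omega(0)$ is injective. By the Lusin--Souslin theorem, $\mathcal Y$ and $X$ are Borel.

We take the weakly continuous representative of $\varrho$. Let $\chi\in\cC_c^\infty(\R^d,[0,1])$ be equal to $1$ on the ball $B_{2R}$, and set
\[
f=\varrho\,u\cdot\nabla\chi,\qquad\varrho_R(t)=\chi\varrho(t)+\int_0^{T_*}|f|\,d\tau-\int_0^tf\,d\tau.
\]
Then $\varrho_R\geqslant\chi\varrho$ has finite mass, and $\dpt\varrho_R+\dvg(\chi\varrho u)=0$. Define $u_R=u$ on $B_{2R}$, and $u_R=\chi\varrho u/\varrho_R$ elsewhere, with $0/0=0$. On $B_{2R}$ we have $\varrho_R=\varrho$, and everywhere $\varrho_R|u_R|^2\leqslant\varrho|u|^2$. Let $\mathbf P_R$ be a superposition measure for $(\varrho_R,u_R)$.

A curve that meets $B_R$ and is not contained in $B_{2R}$ satisfies $\int|\omega'|^2\geqslant R^2/T_*$. These curves have $\mathbf P_R$-measure at most $T_*R^{-2}\iint\varrho|u|^2$. Almost every curve contained in $B_{2R}$ is regular, because
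\[
\int\!\!\int_0^{T_*}(g\mathbf 1_{B_{2R}})(t,\omega(t))\,dt\,d\mathbf P_R(\omega)=\int_0^{T_*}\!\!\int_{B_{2R}}\varrho\,g<\infty.
\]
This is where the assumption $\varrho\in L^2_\loc$ is needed.

Restrict $\mathbf P_R$ to the regular curves contained in $B_{2R}$. The initial marginal $\varrho_0^R\leqslant\varrho_0$ of this restriction is carried by $\mathcal Y$. Its marginal at time $t$ is $X(t)_\#\varrho_0^R\leqslant\varrho(t)$. Both differences $\varrho_0-\varrho_0^R$ and $\varrho(t)-X(t)_\#\varrho_0^R$ have mass $O(R^{-2})$ in $B_R$.

Now let $R\to\infty$. Then $\varrho_0^R\to\varrho_0$ in $L^1_\loc$, so $\varrho_0$ is carried by $\mathcal Y$. Fatou's lemma gives $X(t)_\#\varrho_0\leqslant\varrho(t)$. Conversely, on every bounded Borel set, $\varrho(t)=\lim X(t)_\#\varrho_0^R\leqslant X(t)_\#\varrho_0$.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi and N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 86 (1984).
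\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BCD} E. Bru\'e, M. Colombo and C. De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{CDX} J. Choi, H. Dong and L. Xu, Gradient estimates for Stokes and Navier--Stokes systems with piecewise DMO coefficients, \emph{SIAM J. Math. Anal.} 54 (2022); arXiv:2105.05429.
\bibitem{CDSV} T. Crin-Barat, N. De Nitti, S. \v Skondri\'c and A. Violini, Regularity aspects of Leray--Hopf solutions to the 2D inhomogeneous Navier--Stokes system and applications to weak-strong uniqueness, preprint (2024).
\bibitem{CDL} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008).
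\bibitem{DFP} R. Danchin, F. Fanelli and M. Paicu, A well-posedness result for viscous compressible fluids with only bounded density, \emph{Anal. PDE} 13 (2020).
\bibitem{DM} R. Danchin and P. B. Mucha, A Lagrangian approach for the incompressible Navier--Stokes equations with variable density, \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{Den} I. V. Denisova, Problem of the motion of two compressible fluids separated by a closed free interface, \emph{J. Math. Sci.} 99 (2000).
\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system, \emph{J. Math. Fluid Mech.} 14 (2012).
\bibitem{FH} J. Fischer and S. Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).
\bibitem{GG} F. Gancedo and E. Garc\'ia-Ju\'arez, Global regularity of 2D Navier--Stokes free boundary with small viscosity contrast, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 40 (2023).
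\bibitem{Ger} P. Germain, Weak-strong uniqueness for the isentropic compressible Navier--Stokes system, \emph{J. Math. Fluid Mech.} 13 (2011).
\bibitem{Haj} P. Haj\l asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} 5 (1996).
\bibitem{Hoff02} D. Hoff, Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{Hoff06} D. Hoff, Uniqueness of weak solutions of the Navier--Stokes equations of multidimensional, compressible flow, \emph{SIAM J. Math. Anal.} 37 (2006).
\bibitem{JN} B. J. Jin and A. Novotn\'y, Weak-strong uniqueness for a bi-fluid model for a mixture of non-interacting compressible fluids, \emph{J. Differential Equations} 268 (2019).
\bibitem{KSS} T. Kubo, Y. Shibata and K. Soga, On some two phase problem for compressible and compressible viscous fluid flow separated by sharp interface, \emph{Discrete Contin. Dyn. Syst.} 36 (2016).
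\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models}, Oxford University Press, 1996.
\bibitem{NP} A. Novotn\'y and M. Pokorn\'y, Weak solutions for some compressible multicomponent fluid models, \emph{Arch. Ration. Mech. Anal.} 235 (2020).
\bibitem{Tani} A. Tani, Two-phase free boundary problem for compressible viscous fluid motion, \emph{J. Math. Kyoto Univ.} 24 (1984).
\bibitem{VWY} A. Vasseur, H. Wen and C. Yu, Global weak solution to the viscous two-fluid model with finite energy, \emph{J. Math. Pures Appl.} 125 (2019).
\bibitem{VZ} A. Vasseur and E. Zatorska, Stability of measurable equilibria for compressible two-fluid systems, arXiv:2612.04248.
\bibitem{Wen} H. Wen, On global solutions to a viscous compressible two-fluid model with unconstrained transition to single-phase flow in three dimensions, \emph{Calc. Var. Partial Differential Equations} 60 (2021).
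\bibitem{Z1} S. M. Zodji, A well-posedness result for the compressible two-fluid model with density-dependent viscosity, arXiv:2310.12525.
\bibitem{Z2} S. M. Zodji, Discontinuous solutions for the Navier--Stokes equations with density-dependent viscosity, arXiv:2312.07578.
\bibitem{Z3} S. M. Zodji, Global-in-time discontinuous solutions for the two-phase model of compressible fluids with density-dependent viscosity, arXiv:2510.11383.
\end{thebibliography}
}

\end{document}
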